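\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\grad}{\nabla}
\newcommand{\cS}{\mathcal S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{On the regularity of the Finite Horizon Singular Control Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the parabolic equation with gradient constraint that governs the singular control of Brownian motion over a finite horizon, with a strictly convex running cost, it is shown that the solution is twice continuously differentiable in space and time, in every dimension. Its second derivatives are Lipschitz, which is optimal. Moreover, the entire free boundary is proven to be a smooth hypersurface in space-time, transversal to the direction of control. No monotonicity in time is assumed.
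\end{abstract}

\section{Introduction}

Suppose that a controller may push a Brownian motion in any direction, paying for the length of the displacement, and is charged a convex running cost $h$. If a time $t$ remains, the least expected cost $u(x,t)$ satisfies
\begin{equation}\label{HJB}
\max\{\partial_tu+\delta u-\Delta u-h,\ |\grad u|-1\}=0\qquad\text{in }\R^n\times(0,\infty),
\end{equation}
where $\delta\ge0$ is the discount rate. In general, solutions of equations with a gradient constraint have second derivatives that are only bounded (see \cite{E}, \cite{H} and the example in \cite{CQ}). The \emph{principle of smooth fit} predicts more for convex control problems: $u$ should be a classical solution, and the optimal policy should be a reflection at the smooth boundary of $\{|\grad u|<1\}$.

Soner and Shreve \cite{SS1} confirmed this for the time independent problem in the plane. We use two of their devices: the obstacle problem solved by $|\grad u|^2$, and the gradient flow of $u$. Over a finite horizon, the principle is known when the control acts along one fixed direction \cite{SS2}. Time independent problems with finitely many directions are treated in \cite{WCM} and, very recently, in \cite{CQ}. For \eqref{HJB} itself, the best result known to us is the local boundedness of $\partial_tu$ and $D^2u$, due to Boryc and Kruk \cite{BK1} (see also \cite{CMR}). In \cite{BK2}, following \cite{K}, they describe the optimal policy through a generalized Skorokhod problem designed to bypass the regularity of the free boundary; see the discussion in \cite{DF}. To our knowledge, smooth fit for \eqref{HJB} was open already for $n=2$.

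We prove it in all dimensions, for smooth $h(x,t)$ with $D_x^2h>0$. For $t>0$ the free boundary is a $C^\infty$ hypersurface in space-time, without singular points and transversal to $\grad u$ (Theorem \ref{FB}). The solution is $C^2$ in $(x,t)$ with Lipschitz second derivatives, and it is not $C^3$ near any free boundary point (Theorem \ref{optimal}).

The function $w=\frac12(1-|\grad u|^2)$ solves a parabolic obstacle problem whose right hand side $f$ contains $D^2u$. At the outset $f$ has neither a sign nor any continuity, and nothing prevents the coincidence set from appearing or disappearing suddenly. We adapt the scheme that Athanasopoulos, Caffarelli and Milakis devised for parabolic thin and fractional obstacle problems (\cite{ACM}, \cite{ACM1}). Its ingredients are a one-sided bound on second derivatives in space \emph{and time}, which they call quasi-convexity; the use of positive parabolic density to control the time derivative; and the elliptic theory, applied once time is frozen. Here $u$ is an infimum, so the one-sided bound has the opposite sign.

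Standard facts are collected in \S\ref{SPrel}, and the obstacle problem is derived in \S\ref{SBasic}. In \S\ref{SSign} the one-sided bound in time is used to carry information on a blow-up from one cylinder to its whole past, which shows that $f$ is nonnegative at the free boundary. In \S\ref{SNondeg} we show that $f$ is positive there. This yields the H\"older continuity of $\partial_tu$ and $D^2u$ (\S\ref{STime}). In \S\ref{SFB} we prove that the coincidence set has positive density at \emph{every} free boundary point, so that blow-ups are stationary, and the smoothness follows.

\section{Preliminaries}\label{SPrel}

Points are written $y=(x,t)$, and $\grad$, $D^2$ act on $x$ only. We set
$$L=\Delta-\partial_t,\quad \|y\|=\max\{|x|,|t|^{1/2}\},\quad Q_r=B_r\times(-r^2,0],\quad Q_r^*=B_r\times(-r^2,r^2),$$
and $Q_r(y)=y+Q_r$, $Q_r^*(y)=y+Q^*_r$. A derivative $\partial^m$ in $(x,t)$ has order $|m|$, with $\partial_t$ counted twice. The parabolic H\"older spaces are denoted by $H^a$. The maximum principle and the Schauder and $L^2$ estimates are used freely \cite{L}.

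\begin{prop}\label{growth}
Let $W\ge0$ be continuous.

(a) If $W\le M$ and $|LW|\le M$ in $Q_1^*$, and $W(0)=0$, then $W(y)\le C_nM\|y\|^2$.

(b) If $LW\ge\frac12$ in $\{W>0\}$ and $y\in\overline{\{W>0\}}$, then $\sup_{Q_r(y)}W\ge r^2/(4n+2)$.
\end{prop}

\begin{proof}
These estimates are standard (cf.\ \cite{CPS}). A caloric function $0\le\varphi\le1$ in $Q_1^*$ with $\varphi(0)=0$ vanishes for $t\le0$, so $\varphi\le C\theta^3$ in $Q^*_\theta$. Put $S(r)=\sup_{Q_r^*}W$. By compactness, there is a small $\theta$ such that $S(\theta r)\le\theta^2S(r)$ whenever $S(r)/(Mr^2)$ is large enough. Iteration gives (a). For (b), with $y=0$, apply the maximum principle to $W-(|x|^2-t)/(4n+2)$ in $\{W>0\}$.
\end{proof}

The next statement is the pointwise Schauder estimate \cite{W}. Its proof, by approximation with caloric functions, is the same in $Q_1^*$ as in $Q_1$.

\begin{prop}\label{pointwise}
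Let $0<\alpha<1$ and $\varphi\in W^{2,1}_\infty(Q_1^*)$, with $|L\varphi(y)-c|\le M\|y\|^\alpha$ a.e. Then there is a polynomial $P$ of parabolic degree at most two such that $LP=c$ and $|\varphi-P|\le C\|y\|^{2+\alpha}$ in $Q^*_{1/2}$. The constant $C$ and the coefficients of $P$ are bounded in terms of $n,\alpha,M,c$ and $\|\varphi\|_\infty$.
\end{prop}

The following is a consequence of the commutator lemma \cite[Lemma II.1]{DL}.

\begin{prop}\label{transport}
Let $b(x,t)$ be bounded, continuous and locally Lipschitz in $x$, locally uniformly in $t$. Let $\Phi_\sigma$ be its flow in $x$, with $t$ frozen. Suppose that $\varphi,\psi\in L^\infty_{loc}$ and that $b\cdot\grad\varphi:=\dv(\varphi b)-\varphi\dv b=\psi$ in distributions. Then, for a.e.\ $y$ and a.e.\ $\sigma$,
$$\varphi(\Phi_\sigma y)=\varphi(y)+\int_0^\sigma\psi(\Phi_\tau y)\,d\tau .$$
\end{prop}

Rescaling the H\"older estimate in the boundary Harnack principle \cite[Ch.~11]{CS} gives the next result.

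\begin{prop}\label{BH}
Let $\varphi_1$ and $\varphi_2>0$ be harmonic below the graph of a Lipschitz function on $\R^{n-1}$, and vanish continuously on the graph. If $\varphi_1/\varphi_2$ is bounded, then it is constant.
\end{prop}

Finally, suppose that $\Omega=\{x_n<\gamma(x',t)\}$ near a point, with $\gamma$ Lipschitz for $\|\cdot\|$, and let $d$ be the parabolic distance to the complement. For a non-integer $a>0$ we write $\varphi\in\cS^a$ if, in $\Omega$ near that point,
$$|\partial^m\varphi|\le C_m(1+d^{\,a-|m|})\qquad\text{for all }m.$$

\begin{prop}\label{classes}
$\cS^a$ is an algebra contained in $H^a(\overline\Omega)$. Conversely, if $a>2$, $\varphi\in H^a(\overline\Omega)$ and $L\varphi\in\cS^{a-2}$, then $\varphi\in\cS^a$.
\end{prop}

\begin{proof}
For the first assertion, use Leibniz' rule and integrate in $x_n$. For the second, subtract the Taylor polynomial at $y$ and apply interior estimates in $Q^*_{d(y)/2}(y)$.
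\end{proof}

All the estimates below are local. Constants may depend on $u$, $h$, $\delta$, $n$ and a fixed compact subset of $\R^n\times(0,\infty)$.

\section{Formulation of the problem and basic properties of solutions}\label{SBasic}

Throughout, $\delta\ge0$, $h\in C^\infty(\R^n\times[0,\infty))$, and $D^2h$ is positive definite at every point.

\begin{defn}\label{sol}
A solution is a function $u\ge0$ on $\R^n\times(0,\infty)$ such that

(i) $u$ is convex in $x$;

(ii) $u$ is quasi-concave, meaning that locally $u_{\zeta\zeta}\le C$ for every unit vector $\zeta$ in the variables $(x,t)$;

(iii) \eqref{HJB} holds almost everywhere.
\end{defn}

The term in (ii) follows the usage of \cite{ACM}. By (i) and (ii), $u_t$ and $D^2u$ are locally bounded. By interpolation, $\grad u$ is locally Lipschitz for $\|\cdot\|$.

The control problem produces such a solution. Let $B$ be a Brownian motion, $Z_s=x+\sqrt2B_s+\xi_s$, and
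\begin{equation}\label{value}
u(x,t)=\inf_\xi\mathbb E\Big[\int_0^te^{-\delta s}h(Z_s,t-s)\,ds+\int_{[0,t]}e^{-\delta s}d|\xi|_s+e^{-\delta t}g(Z_t)\Big].
\end{equation}
The infimum is over adapted, right continuous processes of bounded variation with $\xi_{0-}=0$.

\begin{lemma}
Let $g\ge0$ be convex and $C^2$, with $D^2g$ bounded. Let $h\ge0$ satisfy, on bounded time intervals,
$$cI\le D^2h\le CI,\qquad |\grad h_t|^2+|h_t|+|h_{tt}|\le C(1+|x|^2).$$
Then \eqref{value} is a solution.
\end{lemma}

\begin{proof}
The cost is jointly convex in $(x,\xi)$, which gives (i). For (ii) we change time, as in \cite{BCQ}. By Brownian scaling, $u=\inf_\xi J(\cdot\,;\xi)$ over controls on $[0,1]$, where $Z_\tau=x+\sqrt{2t}B_\tau+\xi_\tau$ and
$$J(x,t;\xi)=\mathbb E\Big[t\int_0^1e^{-\delta t\tau}h(Z_\tau,t-t\tau)\,d\tau+\int_{[0,1]}e^{-\delta t\tau}d|\xi|_\tau+e^{-\delta t}g(Z_1)\Big].$$
Let $\xi$ be nearly optimal at a point $y$ of a compact set. Since $h\ge c|x|^2-C$ and $|\grad g|^2\le Cg$, the expectations of $\int_0^1|Z_\tau|^2d\tau$, $|\xi|_1$, $g(Z_1)$ and $|\grad g(Z_1)|^2$ are bounded. Hence the second derivatives of $J(\cdot\,;\xi)$ in $(x,t)$ are bounded near $y$, uniformly in such $\xi$. Therefore $u(y+\zeta)+u(y-\zeta)-2u(y)\le C|\zeta|^2$ for small $\zeta$.

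By dynamic programming, $u$ is a viscosity solution of \eqref{HJB} (see \cite[Ch.~VIII]{FS}, and also \cite{BK1}). By (ii) it is twice differentiable a.e., and (iii) follows.
\end{proof}

From now on $u$ is any solution. We write
$$b=\grad u,\qquad A=D^2u\ge0,\qquad w=\tfrac12(1-|b|^2),\qquad \partial_b=b\cdot\grad,$$
$$\Omega=\{w>0\},\qquad\Lambda=\{w=0\},\qquad\Gamma=\partial\Omega,$$
and $d$ is the parabolic distance to $\Lambda$. Three further functions will be in constant use:
$$G=Lu-\delta u+h,\qquad f=b\cdot\grad h-\delta|b|^2-|A|^2,\qquad z=b\cdot Ab=-\partial_bw .$$
Here $|A|^2=\tr A^2$. We have $G\ge0$, $z\ge0$ and $Ab=-\grad w$. In $\Omega$ we have $G=0$, so $u$ is smooth there, and differentiation gives
\begin{equation}\label{inOmega}
Lw=f,\qquad LA=\delta A-D^2h,\qquad Lf=-2|D^3u|^2+O(1)\le C\qquad\text{in }\Omega.
\end{equation}
Let $\Phi_\sigma$ be the flow of $b$ with $t$ frozen. By Gronwall's lemma it is locally bi-Lipschitz for $\|\cdot\|$, and it preserves null sets.

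\begin{lemma}\label{rays}
If $y=(x,t)\in\Lambda$, then $b(x+\sigma b(y),t)=b(y)$ for all $\sigma\ge0$. Hence $\Phi_\sigma\Lambda\subset\Lambda$ and $\Phi_{-\sigma}\Omega\subset\Omega$ for $\sigma\ge0$. Moreover,
$$\ell(y):=\sup\{\sigma\ge0:\Phi_{-\sigma}y\in\Lambda\}\le u(y).$$
\end{lemma}

\begin{proof}
The function $\sigma\mapsto b(x+\sigma b(y),t)\cdot b(y)$ is nondecreasing, is at most $1$, and equals $1$ at $\sigma=0$. The last assertion holds because $u\ge0$ and $\partial_bu=1$ on $\Lambda$.
\end{proof}

We set $\ell=0$ in $\Omega$.

\begin{lemma}\label{obstacle}
The functions $w_t$ and $D^2w$ are locally bounded, and $Lw=f\chi_\Omega$. Moreover $w\le Cd^2$, $|\grad w|^2\le Cw$, and $\sqrt w$ is locally Lipschitz for $\|\cdot\|$.
\end{lemma}

\begin{proof}
We compare $u$ with its translates. Let
$$u^\sigma(x,t)=\min_{\bar x}\big\{u(\bar x,t)+|x-\bar x|^2/(2\sigma)\big\}.$$
The minimizer satisfies $x=\bar x+\sigma b(\bar x,t)$. The function $u^\sigma$ inherits (i) and (ii), and $(u^\sigma-u)/\sigma+\frac12\to w$ locally uniformly as $\sigma\to0$.

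If $(\bar x,t)\in\Lambda$, then $u^\sigma(x,t)=u(x,t)-\sigma/2$ by Lemma \ref{rays}. So $Lu^\sigma=Lu$ at almost every such $(x,t)$. If $(\bar x,t)\in\Omega$, then a translate of $u$, plus a constant, is smooth near $(x,t)$ and touches $u^\sigma$ from above there. So, at almost every such point,
$$Lu^\sigma(x,t)\le(\delta u-h)(\bar x,t)\le(\delta u-h)(x,t)+C\sigma\le Lu(x,t)+C\sigma .$$
It follows that $Lw\le C$ in distributions. Also $L(w-\varepsilon)^+\ge-C$ for every $\varepsilon>0$, by \eqref{inOmega}. Hence $|Lw|\le C$, so $w\in W^{2,1}_{p,loc}$ for $p<\infty$ and $Lw=f\chi_\Omega$. Proposition \ref{growth}(a) gives $w\le Cd^2$.

Interior estimates applied to $A$ give $|\partial^mf|\le C_md^{-|m|}$ in $\Omega$ near $\Gamma$. Applied next to $w$, they give $|D^2w|+|w_t|\le C$. The remaining assertions follow, since $w\ge0$.
\end{proof}

\begin{lemma}\label{alongflow}
Along almost every flow line, $G$ and $f$ are Lipschitz, with $\partial_bG=f\chi_\Lambda$ and
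\begin{equation}\label{Xf}
\partial_bf=b\cdot D^2h\,b+2\tr A^3+2\tr(AD^2w)-\grad w\cdot(\grad h-2\delta b).
\end{equation}
Consequently $f\ge0$ and $G\le C\ell$ almost everywhere in $\Lambda$.
\end{lemma}

\begin{proof}
Mollify $u$ and differentiate $\frac12|\grad u|^2$. In the limit we obtain, in distributions,
$$\partial_bu_t=-w_t,\qquad\partial_bA=-D^2w-A^2 .$$
Proposition \ref{transport} then gives \eqref{Xf} and $\partial_bG=f-Lw=f\chi_\Lambda$. Almost everywhere in $\Lambda$ we have $\grad w=0$ and $D^2w=0$, so $\partial_bf\ge0$ there. As $G=0$ in $\Omega$, for a.e.\ $y\in\Lambda$
$$0\le G(y)=\int_0^{\ell(y)}f(\Phi_{-\sigma}y)\,d\sigma\le\ell(y)f(y).$$
The set $\Lambda\cap\{\ell=0\}$ meets each flow line at most once, so it is null. The lemma follows.
\end{proof}

\section{Sign of the right hand side}\label{SSign}

We fix a point $y_0\in\Gamma$. The strict convexity of $h$ provides a positive strict supersolution.

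\begin{lemma}\label{v}
There are $\rho_0,c_1>0$ with the following property. Let $y\in\Omega\cap Q^*_{\rho_0}(y_0)$, $e=b(y)$ and $v=e\cdot Ae$. Then $v\ge0$, $v(y)=z(y)$, and $Lv\le-c_1$ in $\Omega\cap Q^*_{2\rho_0}(y_0)$.
\end{lemma}

\begin{proof}
We have $Lv=\delta v-e\cdot D^2h\,e$ and $Ae=-\grad w+A(e-b)=O(\rho_0)$. Also $|e|\ge\frac12$ if $\rho_0$ is small.
\end{proof}

We now set up a blow-up that will be used twice. Let $y_k=(x_k,t_k)\in\Omega$ tend to $y_0$, and let $r_k$ be the largest $r\le\rho_0$ with $Q_r(y_k)\subset\Omega$. Comparing $v$ with a paraboloid in that cylinder gives $c_1r_k^2\le(2n+1)z(y_k)$. Since $z\le|\grad w|$, we have $r_k\to0$, and the closure of $Q_{r_k}(y_k)$ meets $\Lambda$. Put
$$U_k(x,t)=\frac{u(x_k+r_kx,t_k+r_k^2t)-u(y_k)-r_kb(y_k)\cdot x}{r_k^2},\qquad W_k(x,t)=\frac{w(x_k+r_kx,t_k+r_k^2t)}{r_k^2}.$$
Let $f_k$ and $G_k$ denote $f$ and $G$ in the new variables. With the constants $c_*=(h-\delta u)(y_0)$ and $f_*=(b\cdot\grad h)(y_0)-\delta$, we have, locally uniformly,
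\begin{equation}\label{scaled}
LU_k=G_k-c_*+o(1),\qquad f_k=f_*-|D^2U_k|^2+o(1).
\end{equation}
Along a subsequence, $U_k\to U$ and $W_k\to W$ locally uniformly in $\R^{n+1}$, together with their spatial gradients. The convergence is smooth in $Q_r$ for every $r<1$. The limits have bounded time derivatives and Hessians, and
\begin{equation}\label{touch}
W\ge0,\qquad W(y^*)=|\grad W(y^*)|=0\quad\text{for some }y^*=(x^*,t^*)\in\overline{Q_1}.
\end{equation}
By quasi-concavity $\partial_{tt}U_k\le Cr_k^2$. Hence \emph{$U$ is concave in $t$}.

\begin{thm}\label{sign}
At every $y_0\in\Gamma$, $\ \liminf_{\Omega\ni y\to y_0}f(y)\ge0$.
\end{thm}

\begin{proof}
Suppose that the lower limit is $m<0$, and blow up along a sequence with $f(y_k)\to m$. Step I is modelled on Caffarelli's proof of almost convexity \cite{C}. It does not suffice here, because $y^*$ may lie on the bottom of $Q_1$.

\textit{Step I: $U$ is a polynomial in $Q_1$.} In $Q_1$ we have $LU=-c_*$ and $f_*-|D^2U|^2\ge m$, with equality at the origin. Since $L|D^2U|^2=2|D^3U|^2$, the strong maximum principle gives $D^3U=0$ in $Q_1$. So $U$ coincides in $Q_1$ with a polynomial $P$, quadratic in $x$ and affine in $t$, such that $LP=-c_*$ and $f_*-|D^2P|^2=m$.

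\textit{Step II: $U=P$ in $\mathcal C:=B_1\times(-\infty,0)$.} By concavity in $t$, $U\le P$ in $\mathcal C$. Since $G_k\ge0$, \eqref{scaled} gives $L(U-P)\ge0$. Thus $U-P$ is a subsolution which attains its maximum throughout $Q_1$, and so it vanishes in $\mathcal C$.

\textit{Step III: Conclusion.} By Step II, $G_k\to0$ weakly in $\mathcal C$. These functions are nonnegative and bounded, so they converge in $L^2_{loc}(\mathcal C)$. The $L^2$ estimate gives $D^2U_k\to D^2P$, and hence $f_k\to m$, in $L^2_{loc}(\mathcal C)$.

But $f\ge0$ a.e.\ in $\Lambda$ by Lemma \ref{alongflow}. So the measure of the rescaled coincidence sets tends to zero locally in $\mathcal C$, and therefore $LW=m$ in $\mathcal C$. The function $W-|m|(1-|x|^2)/(2n)$ is caloric and bounded below in $\mathcal C$, and nonnegative on its lateral boundary. It is therefore nonnegative in $\overline{\mathcal C}$. This contradicts \eqref{touch}, whether $|x^*|<1$ or $|x^*|=1$.
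\end{proof}

The next lemma is a variant of the localization argument of Alt \cite{Alt}.

\begin{lemma}\label{compare}
Let $\rho\le\rho_0$. Let $\varphi$ be bounded and continuous in $\Omega\cap Q^*_{2\rho}(y_0)$, with $L\varphi\le C$ there and $\liminf\varphi\ge0$ at the points of $\Gamma\cap Q^*_{2\rho}(y_0)$. Then $\varphi\ge-Kz$ in $\Omega\cap Q_\rho^*(y_0)$, for some constant $K$.
\end{lemma}

\begin{proof}
Given $\bar y=(\bar x,\bar t)\in\Omega\cap Q^*_\rho(y_0)$, let $v$ be the function that Lemma \ref{v} associates with $\bar y$. Consider
$$\varphi+K\Big(v+\frac{c_1}{4n+2}\big(|x-\bar x|^2+\bar t-t\big)\Big)\qquad\text{in }\Omega\cap Q_\rho(\bar y).$$
For $K$ large, independently of $\bar y$, this is a supersolution. It has nonnegative lower limits on $\Gamma$ and on the parabolic boundary of the cylinder. Hence it is nonnegative at $\bar y$.
\end{proof}

By \eqref{inOmega} and Theorem \ref{sign}, the lemma applies to $f$, so that
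\begin{equation}\label{F}
F:=f+Kz\ge0\qquad\text{in }\Omega\cap Q^*_{\rho_0}(y_0).
\end{equation}
A second consequence of Theorem \ref{sign} is that, near $\Gamma$, $w$ decays along the flow faster than any exponential.

\begin{lemma}\label{fast}
For every $N>0$ there is $r>0$ such that $z\ge Nw$ in $\Omega\cap Q^*_{\rho_0}(y_0)\cap\{d\le r\}$.
\end{lemma}

\begin{proof}
Let $\kappa$ and $\rho\le\rho_0$ be small numbers to be chosen, and put $r=\rho e^{-N/\kappa}$. Given $\bar y$ in the set above, let
$$R=(|x-\bar x|^2+\bar t-t+r^2)^{1/2},\qquad\theta=\kappa\log(\rho/R),\qquad O=\Omega\cap\{R<\rho,\ t\le\bar t\}.$$
In $O$ we have $0\le\theta\le N$ and $d\le2R$, so $w\le CR^2$ and $|\grad w|\le CR$. Hence
$$L(\theta w)=\theta f+2\grad\theta\cdot\grad w+wL\theta\ge-N\sup_Of^--C\kappa .$$
Fix $\kappa$ with $C\kappa\le c_1/2$. By Theorem \ref{sign} and compactness, we can then fix $\rho$ with $N\sup_Of^-\le c_1/2$. Now $v-\theta w$ is a supersolution in $O$, and $\theta w$ vanishes on $\Gamma$ and on $\{R=\rho\}$. Thus $z(\bar y)=v(\bar y)\ge Nw(\bar y)$.
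\end{proof}

\section{Non-degeneracy}\label{SNondeg}

The only term of \eqref{Xf} that competes with the convexity of $h$ is the one containing $D^2w$. We show that it is negligible wherever $f$ is small. Harnack's inequality would give this only at earlier times. Lemma \ref{fast} removes the time lag.

\begin{lemma}\label{key}
If $\Omega\ni y_k\to y_0$ and $f(y_k)\to0$, then $D^2w(y_k)\to0$.
\end{lemma}

\begin{proof}
We blow up as in \S\ref{SSign}. Since $D^2w(y_k)=D^2W_k(0)$, it suffices to show that every subsequence has a further subsequence for which $W=0$ in $Q_1$. There are two cases.

\underline{Case 1:} There are $R\ge1$, $\sigma_0>0$ and, along a subsequence, points $y_k'\in Q_{Rr_k}(y_k)$ with $\ell(y_k')\ge\sigma_0$.

We may assume $\sigma_0\le\rho_0/2$. Let $y\in Q_{r_k}(y_k)$ and $0\le\sigma\le\sigma_0$. The point $\Phi_{-\sigma}y\in\Omega$ is within distance $CRr_k$ of $\Phi_{-\sigma}y_k'\in\Lambda$. By Lemma \ref{fast}, there are numbers $N_k\to\infty$ such that
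$$\frac{d}{d\sigma}w(\Phi_{-\sigma}y)=z(\Phi_{-\sigma}y)\ge N_kw(\Phi_{-\sigma}y).$$
Therefore $w(y)\le e^{-N_k\sigma_0}w(\Phi_{-\sigma_0}y)\le Ce^{-N_k\sigma_0}R^2r_k^2$, and $W=0$ in $Q_1$.

\underline{Case 2:} For every $R$, the supremum of $\ell$ over $Q_{Rr_k}(y_k)$ tends to zero.

By Lemma \ref{alongflow}, $G_k\to0$ in $L^\infty(Q_R)$ for every $R$. So $LU=-c_*$ in $\{t<0\}$, and $D^2U_k\to D^2U$ in $L^2_{loc}$ there. By Liouville's theorem the bounded caloric function $D^2U$ is constant. As $f_k(0)\to0$, \eqref{scaled} gives $|D^2U|^2=f_*$, and then $f_k\to0$ in $L^2_{loc}(\{t<0\})$.

Thus $W$ is caloric in $\{t<0\}$. Having quadratic growth, it is a polynomial there. By \eqref{touch} and the strong maximum principle it vanishes for $t\le t^*$, and hence for all $t\le0$.
\end{proof}

\begin{thm}\label{nondeg}
There is $c_0>0$ such that $f\ge c_0$ in $\Omega$ near $y_0$.
\end{thm}

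\begin{proof}
In $\Omega$ we have $\partial_bz=-b\cdot D^2w\,b+|\grad w|^2$. Together with \eqref{Xf} and $A\ge0$, this shows that the function $F$ in \eqref{F} satisfies
$$\partial_bF\ge b\cdot D^2h\,b-C(|D^2w|+|\grad w|).$$
Since $F\ge0$, and $z,\grad w\to0$ at $y_0$, Lemma \ref{key} provides $\eta\le\rho_0/2$ and $c_2\in(0,1)$ such that
$$\partial_bF\ge c_2\qquad\text{in }\Omega\cap Q^*_{2\eta}(y_0)\cap\{F\le\eta\}.$$
Suppose that $F(y)<c_2\eta$ at some $y\in\Omega\cap Q^*_\eta(y_0)$. The curve $\Phi_{-\sigma}y$, $0\le\sigma\le\eta$, stays in $\Omega\cap Q^*_{2\eta}(y_0)$. Along it $F$ decreases at a rate of at least $c_2$, so $F$ becomes negative. This contradicts \eqref{F}. Hence $F\ge c_2\eta$ in $\Omega\cap Q^*_\eta(y_0)$, and the theorem follows because $z\to0$ at $y_0$.
\end{proof}

\section{Continuity of the time derivative and of the Hessian}\label{STime}

A jump of $u_t$ or of $D^2u$ across $\Gamma$ would show up in $G$, which is controlled by $\ell$. We now estimate $\ell$.

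\begin{lemma}\label{short}
There is $\alpha\in(0,1)$ such that $\ell\le Cr^\alpha$ in $Q^*_r(y_1)$, for all $y_1\in\Gamma$ near $y_0$ and all small $r$.
\end{lemma}

\begin{proof}
Let $\beta=1-\alpha/2$. Since $f\ge c_0$ and $|\grad w|^2\le Cw$, for small $\alpha$ we have, in $\Omega$ near $y_0$,
$$Lw^\beta=\beta w^{\beta-2}\big(fw-\tfrac\alpha2|\grad w|^2\big)\ge0 .$$
Lemma \ref{compare}, applied to $-w^\beta$, gives $z\ge cw^\beta$. In other words, $\partial_bw^{\alpha/2}\le-c$ in $\Omega$ near $y_0$. Integrating along the backward flow from points of $\Omega$ that tend to $y_1$, we find $\sqrt w(\Phi_{-\sigma}y_1)\ge(c\sigma)^{1/\alpha}$ for small $\sigma$. As $\sqrt w$ and $\Phi_{-\sigma}$ are Lipschitz for $\|\cdot\|$,
$$\sqrt w(\Phi_{-\sigma}y)\ge(c\sigma)^{1/\alpha}-Cr\qquad\text{for }y\in Q_r^*(y_1).$$
The right hand side is positive when $\sigma$ is a large multiple of $r^\alpha$.
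\end{proof}

\begin{thm}\label{holder}
Near $y_0$, the functions $u_t$, $D^2u$ and $f$ extend from $\Omega$ to $\Gamma$. For $y\in\overline\Omega$ and $y_1\in\Gamma$, each of them differs at $y$ from its value at $y_1$ by at most $C\|y-y_1\|^\alpha$. Moreover,
\begin{equation}\label{S2}
|\partial^mu|\le C_m(1+d^{\,2+\alpha-|m|})\qquad\text{in $\Omega$ near $y_0$, for all $m$.}
\end{equation}
\end{thm}

\begin{proof}
By Lemmas \ref{alongflow} and \ref{short}, $|Lu(y)-(\delta u-h)(y_1)|\le C\|y-y_1\|^\alpha$ for a.e.\ $y$ near $y_1$. Proposition \ref{pointwise} gives polynomials $P_{y_1}$ with $|u-P_{y_1}|\le C\|y-y_1\|^{2+\alpha}$, uniformly in $y_1$. Comparing two of them shows that $D^2P_{y_1}$ and $\partial_tP_{y_1}$ are $\alpha$-H\"older functions of $y_1$.

Let $y\in\Omega$, and let $y_1\in\Gamma$ be a nearest point. In $Q^*_{d(y)}(y)$, the function $(L-\delta)(u-P_{y_1})$ is $O(d(y))$ and has bounded derivatives. Interior estimates give $|\partial^m(u-P_{y_1})(y)|\le C_md(y)^{2+\alpha-|m|}$. All the assertions follow.
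\end{proof}

\section{Free boundary regularity}\label{SFB}

\begin{thm}\label{FB}
Let $u$ be a solution of \eqref{HJB} and $y_0\in\Gamma$. Choose coordinates with $\grad u(y_0)=e_n$. Then, near $y_0$,
$$\Omega=\{x_n<\gamma(x',t)\}\qquad\text{with }\gamma\in C^\infty,$$
and $u$ is $C^\infty$ in $\Omega$ up to $\Gamma$.
\end{thm}

We first show that $\Gamma$ is a graph. In particular, $\Lambda$ has positive parabolic density at each point of $\Gamma$.

\begin{lemma}\label{graph}
Near $y_0$ we have $z\ge c\sqrt w$ and $-w_{x_n}\ge c\sqrt w$. Moreover, $\Omega=\{x_n<\gamma(x',t)\}$ with $\gamma$ Lipschitz for $\|\cdot\|$, and $\sqrt w$, $d$ and $(\gamma-x_n)^+$ are comparable.
\end{lemma}

\begin{proof}
We work in $\Omega$ near $y_0$, where $|\grad f|\le Cd^{\alpha-1}$ by \eqref{S2}. Let
$$V=\max\{|\grad w|,\sqrt{c_0w}\}.$$
Kato's inequality gives $L|\grad w|\ge-|\grad f|$. Also $L\sqrt w=\frac14w^{-3/2}(2fw-|\grad w|^2)\ge0$ in the open set $\{|\grad w|^2<2c_0w\}$, which contains $\{V=\sqrt{c_0w}\}$. Hence $LV\ge-Cd^{\alpha-1}$.

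To absorb this error, let $\Theta=|\grad w|^2+\mu w$, with $\mu=\alpha c_0/2$, and let $q=(1+\alpha)/2$. Writing $s=|D^2w|$, we have
$$L\Theta\ge2s^2+\mu c_0-Cd^\alpha,\qquad|\grad\Theta|^2\le(2s+\mu)^2\Theta,\qquad\Theta\le Cd^2 .$$
Moreover $2s^2-(1-q)(2s+\mu)^2\ge2\alpha s^2-2s\mu-\mu^2/2\ge-\mu^2/\alpha$. Therefore, for small $d$,
$$L\Theta^q\ge q\Theta^{q-1}\big(\mu c_0-\mu^2/\alpha-Cd^\alpha\big)\ge c\,d^{\alpha-1}.$$
Lemma \ref{compare} now applies to $-V-M\Theta^q$, with $M$ large, and gives $z\ge c\sqrt w$.

Since $|\grad w|\le C\sqrt w$ and $b$ is close to $e_n$, we also get $-w_{x_n}\ge c\sqrt w$, with a smaller $c$. Thus $\sqrt w$ is Lipschitz for $\|\cdot\|$, and it decreases in $x_n$ at a fixed rate wherever it is positive. The remaining assertions follow.
\end{proof}

For $y_1=(x_1,t_1)\in\Gamma$ near $y_0$, set
$$w_{y_1,r}(x,t)=\frac{w(x_1+rx,t_1+r^2t)}{f(y_1)r^2}.$$
By Theorem \ref{holder}, $Lw_{y_1,r}=(1+O(r^\alpha))\chi_{\{w_{y_1,r}>0\}}$ on bounded sets.

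\begin{lemma}\label{blowup}
Along a sequence $r\to0$, $w_{y_0,r}$ converges locally uniformly in $\R^{n+1}$ to $\frac12((x\cdot\nu)^+)^2$, for some unit vector $\nu$.
\end{lemma}

\begin{proof}
By Lemmas \ref{obstacle} and \ref{graph}, a subsequence converges to a function $W$ with $W_t$ bounded, $LW=\chi_{\{W>0\}}$ and $|\grad W|\le-CW_{x_n}$. Moreover, $\sqrt W$ is comparable to $(\gamma_\infty-x_n)^+$, where $\gamma_\infty$ is Lipschitz for $\|\cdot\|$ and $\gamma_\infty(0)=0$.

\textit{Step I: $W$ does not depend on $t$.} As in \cite{ACM}, we combine the density of the coincidence set with the heat kernel. For fixed $\tau$, the function $\varphi=|W(x,t+\tau)-W(x,t)|$ is bounded. It is subcaloric by Kato's inequality, since $\chi_{\{W>0\}}$ is a nondecreasing function of $W$.

Fix a point $y=(x,t)$. For $R$ large, $\varphi(\cdot,t-R^2)$ vanishes in a cone $\{\xi_n\ge C(|\xi'|+R)\}$. The heat kernel centered at $x$, at time $R^2$, gives this cone a mass of at least $c>0$, with $c$ independent of $y$. Hence $\varphi(y)\le(1-c)\sup\varphi$ for every $y$, and $\varphi\equiv0$.

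\textit{Step II: The elliptic profile.} The derivatives of $W$ are now harmonic below a Lipschitz graph and vanish on it. By Proposition \ref{BH} they are multiples of $W_{x_n}$. So $W$ depends on one variable, and the lemma follows.
\end{proof}

Next comes an improvement of flatness of a well known type (cf.\ \cite{LM}). We include the proof because we need it on both sides in time. Let $p_{\nu,a}=\frac12((x\cdot\nu-a)^+)^2$, with $|\nu|=1$.

\begin{lemma}\label{flat}
There are $\theta,\kappa,\varepsilon_0\in(0,1)$, depending on $n$ and $\alpha$, with the following property. Let $0\le W\in W^{2,1}_\infty(Q_1^*)$ satisfy $LW=g\chi_{\{W>0\}}$ and $0\in\partial\{W>0\}$. Suppose that $|W-p_{\nu,a}|\le\varepsilon\le\varepsilon_0$ and $|g-1|\le\kappa\varepsilon$ in $Q_1^*$. Then $|a|\le C\sqrt\varepsilon$, and there are $\nu',a'$ with
$$|\nu'-\nu|+|a'-a|\le C\varepsilon,\qquad|W-p_{\nu',a'}|\le\theta^{2+\alpha}\varepsilon\quad\text{in }Q^*_\theta .$$
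\end{lemma}

\begin{proof}
After a rotation $\nu$ is a fixed vector. By Proposition \ref{growth}(b), $W=0$ in $Q^*_{3/4}\cap\{x\cdot\nu\le a-C\sqrt\varepsilon\}$. Also $W>0$ where $x\cdot\nu>a+\sqrt{2\varepsilon}$. Hence $|a|\le C\sqrt\varepsilon$.

Let $\varphi=(W-p_{\nu,a})/\varepsilon$. Then $|\varphi|\le1$, and $L|\varphi|\ge-\kappa$ by Kato's inequality. A barrier gives $|\varphi|\le C(x\cdot\nu+C\sqrt\varepsilon)^+$ in $Q^*_{2/3}$. In addition, $|L\varphi|\le\kappa$ where $x\cdot\nu>C\sqrt\varepsilon$.

Consider any sequence of such functions with $\varepsilon,\kappa\to0$. A subsequence converges uniformly in $Q^*_{1/2}$ to a function $\varphi_\infty$, which is caloric for $x\cdot\nu>0$ and zero for $x\cdot\nu\le0$. By odd reflection, there are $k_0\in\R$ and a vector $k\perp\nu$, with $|k_0|+|k|\le C_n$, such that
$$|\varphi_\infty-(x\cdot\nu)^+(k_0+k\cdot x)|\le C_n\theta^3\qquad\text{in }Q^*_\theta .$$
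Take $\nu'=(\nu+\varepsilon k)/|\nu+\varepsilon k|$ and $a'=a-\varepsilon k_0$. Then $(p_{\nu',a'}-p_{\nu,a})/\varepsilon\to(x\cdot\nu)^+(k_0+k\cdot x)$ uniformly. Fixing $\theta$ with $2C_n\theta^3\le\theta^{2+\alpha}$, we obtain the lemma by contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FB}]
\textit{Step I: $u,w\in\cS^{2+\alpha}$.} For $u$ this is \eqref{S2}. By Lemma \ref{blowup} and continuity, there is a small $r_0$ such that $w_{y_1,r_0}$ satisfies the hypotheses of Lemma \ref{flat} with $\varepsilon=\varepsilon_0$, for all $y_1\in\Gamma$ near $y_0$. We iterate the lemma at the scales $r_0\theta^j$, with $\varepsilon=\varepsilon_0\theta^{j\alpha}$. The approximating hyperplanes converge geometrically, and their limit passes through $x_1$ because $|a|\le C\sqrt\varepsilon$ at each step. Thus there is a unit vector $\nu=\nu(y_1)$ with
$$\Big|w(y)-\tfrac12f(y_1)\big(((x-x_1)\cdot\nu)^+\big)^2\Big|\le C\|y-y_1\|^{2+\alpha}.$$

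Let $y\in\Omega$ be close to $\Gamma$, and let $y_1$ be a nearest point. In $Q^*_{d(y)/2}(y)$ we have $w\ge c\,d(y)^2$, which forces $(x-x_1)\cdot\nu>0$ there. Interior estimates for $w-\frac12f(y_1)((x-x_1)\cdot\nu)^2$, together with Theorem \ref{holder}, give $w\in\cS^{2+\alpha}$. On $\Gamma$ we get $w_t=0$ and $D^2w=f\,\nu\otimes\nu$. By Lemma \ref{graph}, $\nu\cdot e_n\le-c$.

\textit{Step II: If $a>2$ and $u,w\in\cS^a$, then $u\in\cS^{a+1}$.} We gain a derivative by integrating along the oblique field $b$, a device familiar from oblique derivative problems \cite{L2}. For $m\ne0$, differentiating $\frac12|\grad u|^2=\frac12-w$ gives
$$\partial_b\partial^mu=-\partial^mw-\frac12\sum_{0<m'<m}\binom m{m'}\grad\partial^{m'}u\cdot\grad\partial^{m-m'}u .$$
Since $a>2$ and $1\le|m'|\le|m|-1$, the right hand side is bounded by $C(1+d^{\,a-|m|})$. By Lemma \ref{graph}, $d(\Phi_{-\sigma}y)\ge c(d(y)+\sigma)$ for $0\le\sigma\le\sigma_0$, where $\sigma_0$ is small and fixed. Integrating in $\sigma$,
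$$|\partial^mu(y)|\le|\partial^mu(\Phi_{-\sigma_0}y)|+C\int_0^{\sigma_0}\big(1+(d(y)+\sigma)^{a-|m|}\big)d\sigma\le C\big(1+d(y)^{a+1-|m|}\big).$$

\textit{Step III: Under the same hypotheses, $w\in\cS^{a+1}$ and $\gamma\in H^a$.} By Step II, $f\in\cS^{a-1}\subset H^{a-1}(\overline\Omega)$. Since $w_{x_nx_n}>0$ near $y_0$, we can use the hodograph--Legendre transform of \cite{KN},
$$\xi=(x',-w_{x_n}),\qquad\psi(\xi,t)=w+x_n\xi_n .$$
Then $x_n=\psi_n$, $\psi\in H^a$, $\psi=0$ on $\{\xi_n=0\}$, and in $\{\xi_n>0\}$
$$\sum_{i<n}\Big(\psi_{ii}-\frac{\psi_{in}^2}{\psi_{nn}}\Big)-\frac1{\psi_{nn}}-\psi_t=\tilde f:=f(\xi',\psi_n,t)\in H^{a-1}.$$
This equation is uniformly parabolic at $\psi$, and its linearization has coefficients in $H^{a-2}$. Tangential difference quotients and the Schauder estimates give $\psi_i\in H^a$ for $i<n$.

The function $\psi_n$ solves the linearized equation with right hand side $\tilde f_n\in H^{a-2}$. On $\{\xi_n=0\}$ it satisfies the Neumann condition $\psi_{nn}=-(1+\sum_{i<n}\psi_{in}^2)/\tilde f\in H^{a-1}$. So $\psi_n\in H^a$, and the equation gives $\psi\in H^{a+1}$. Therefore $\gamma=\psi_n(\cdot,0,\cdot)\in H^a$ and $w\in H^{a+1}(\overline\Omega)$. By Proposition \ref{classes}, $w\in\cS^{a+1}$.

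By induction, $\Gamma$ and $u|_{\overline\Omega}$ have any prescribed number of derivatives near $y_0$. Since $y_0\in\Gamma$ is arbitrary, the theorem follows.
\end{proof}

It remains to pass to the other side of the free boundary.

\begin{thm}\label{optimal}
Every solution $u$ of \eqref{HJB} is of class $C^2$ in the variables $(x,t)$ on $\R^n\times(0,\infty)$, and its second derivatives are locally Lipschitz. It is $C^\infty$ up to $\Gamma$ from either side, and it is not $C^3$ near any point of $\Gamma$.
\end{thm}

\begin{proof}
By Lemma \ref{rays}, the smooth map
$$\Xi:\Gamma\times[0,\infty)\to\Lambda,\qquad\Xi(y,\sigma)=\Phi_\sigma y=(x+\sigma b(y),t),$$
is onto. It is one to one, because a flow line crosses $\Gamma$ transversally and then stays in the interior of $\Lambda$.

Let $A$ be the limit of $D^2u$ from $\Omega$ at $y\in\Gamma$, so that $A\ge0$ and $Ab=0$. For fixed $t$, the differential of $\Xi$ sends a spatial tangent vector $\tau$ to $(I+\sigma A)\tau$. It sends $\partial_\sigma$ to $b=(I+\sigma A)b$. As $b$ is transversal, the differential is invertible, and $\Xi$ is a diffeomorphism. Since $u(\Xi(y,\sigma))=u(y)+\sigma$, the function $u$ is smooth in $\Lambda$ up to $\Gamma$.

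The restrictions of $u$ to the two sides agree on $\Gamma$. In the transversal direction $(b,0)$, both have first derivative $1$ and second derivative $0$. Hence all their derivatives in $(x,t)$ of order at most two agree on $\Gamma$, which proves the regularity statement. The third derivative in that direction is $0$ from $\Lambda$. From $\Omega$ it equals
$$b\cdot(\partial_bA)b=-b\cdot D^2w\,b=-f\,(b\cdot\nu)^2<0 .\qedhere$$
\end{proof}

\begin{remark}
In the generalized Skorokhod problem introduced in \cite{K}, the state may jump along segments of the free boundary that are parallel to the direction of reflection. By Theorem \ref{FB}, \eqref{HJB} has no such segments for $t>0$. Both the domain and the reflection field $-\grad u$ are smooth, so the associated reflection problem is a classical one. We have not studied the limit $t\to0$, nor running costs whose Hessian degenerates.
\end{remark}

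\end{document}
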